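\documentclass[12pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\G}{\mathrm{G}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

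\title[Embedding problems and the Mordell--Weil theorem]{Embedding problems over fields satisfying the Mordell--Weil theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
D\`ebes and Deschamps conjectured that finite split embedding problems always have regular solutions. The known proofs require fields with many rational points, over which the finiteness theorems of Diophantine geometry fail. We construct a field $K$ of transcendence degree one over $\Q$ over which the conjecture holds together with the theorems of Mordell--Weil and Faltings. The absolute Galois group of $K$ is free, and a variety over $K$ has the Hilbert property if and only if its Albanese variety is trivial. This strengthens results of Koenigsmann and of Ye on the regular inverse Galois problem over non-ample fields.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

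Geometric inverse Galois theory turns questions about the absolute Galois group $\G_k$ of a field $k$ into questions about rational points. A finite group, or a finite embedding problem, gives rise to a family of $k$-varieties, and one needs a point on one of them. Accordingly, the general theorems of the subject concern fields with an abundance of rational points. The fields of main interest lie at the other extreme, since the theorems of Mordell--Weil and Faltings make rational points scarce over $\Q$ and its finitely generated extensions. This paper asks whether the Galois theory of the first kind of field is compatible with the arithmetic of the second.

On the Galois side, the expected picture is the following conjecture of D\`ebes and Deschamps \cite{DD97}, which we state in the form given in \cite[\S7]{BSF13}.\footnote{The terminology is recalled in \S\ref{ssec:ep}. There is also a version of the conjecture for embedding problems over $k(T)$ that do not come from $k$. We do not treat that version.}

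\begin{conjecture} \label{conj:DD}
Let $k$ be a field. Then every finite split embedding problem over $k$ has a regular solution.
\end{conjecture}

\noindent
Conjecture \ref{conj:DD} was proved for ample fields\footnote{A field $k$ is \emph{ample}, or \emph{large}, if every $k$-curve with a smooth $k$-point has infinitely many $k$-points.} by Pop \cite{Pop96}; see also \cite{HJ98}. The Mordell conjecture fails over such a field by definition, and in characteristic zero every non-zero abelian variety over it has infinite rank \cite{FP10}. Bary-Soroker and Fehm \cite[\S7]{BSF13} report the speculation that Conjecture \ref{conj:DD} might hold for ample fields only, and they ask whether some non-ample field satisfies it.

More is known about the regular inverse Galois problem, which is a special case of the conjecture. Koenigsmann \cite{Koe04} solved it over a field that has no ample subfield. Recently, Ye \cite{Ye26} solved it over the curve-excluding fields of Johnson and Ye, and over certain fields excluding a subvariety of an abelian variety. Ye's main observation is that, by a theorem of Landesman and Levy \cite{LL25}, suitable Hurwitz spaces have trivial Albanese variety.

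We show that the whole conjecture can hold over a field that satisfies the Mordell--Weil theorem for all abelian varieties at once, and that one transcendental element suffices.

\begin{theorem} \label{thm:intro}
There is an algebraic extension $K$ of $\Q(t)$, regular over $\Q$, with the following properties.
\begin{enumerate}
\item Conjecture \ref{conj:DD} holds over every algebraic extension of $K$.
\item For every finite extension $K'/K$ and every abelian variety $A$ over $K'$, the group $A(K')$ is finitely generated.
\item The field $K$ is Hilbertian, and $\G_K$ is the free profinite group of countably infinite rank.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:intro}
Let $K'$ be a finite extension of this field $K$. Then every curve of genus at least $2$ over $K'$ has only finitely many $K'$-points. In particular, $K'$ satisfies Conjecture \ref{conj:DD} but has no ample subfield.
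\end{corollary}

\noindent
Theorem \ref{thm:intro} is deduced from the more precise Theorem \ref{thm:main}. There, $\Q(t)$ is replaced by any function field of one variable over a finitely generated field of characteristic zero, and the varieties with the Hilbert property over $K$ are determined. It also follows that the Tate conjecture for homomorphisms of abelian varieties holds over $K$ (Corollary \ref{cor:tate}). The transcendence degree is kept equal to one by a specialization theorem for Mordell--Weil groups that gives surjectivity as well as injectivity (Proposition \ref{prop:curve}). We do not know whether $K$ can be taken algebraic over $\Q$; see Remark \ref{rem:algebraic}.

\section{Terminology and notation} \label{sec:basics}

In this section we fix our conventions on embedding problems, varieties, and abelian schemes. From now on, all fields have characteristic zero. Let $k$ be a field and $\overline{k}$ an algebraic closure of $k$.

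\subsection{Finite embedding problems} \label{ssec:ep}

A \emph{finite embedding problem} over $k$ is an epimorphism $\alpha : G \rightarrow \Gal(L/k)$, where $G$ is a finite group and $L/k$ is a Galois extension. It is \emph{split} if $\alpha$ has a homomorphic section. A \emph{solution} is an epimorphism $\G_k \rightarrow G$ whose composition with $\alpha$ is the restriction to $L$. A \emph{regular solution} consists of a Galois extension $E/k(T)$ with $E \cap \overline{k} = L$ and an isomorphism $\Gal(E/k(T)) \rightarrow G$ whose composition with $\alpha$ is the restriction to $L$. If $M/k$ is a regular extension, we identify $\Gal(LM/M)$ with $\Gal(L/k)$ and write $\alpha_M$ for the resulting embedding problem over $M$.

\subsection{Varieties} \label{ssec:var}

A \emph{$k$-variety} is a geometrically integral separated $k$-scheme of finite type, and a \emph{curve} is a variety of dimension one. The \emph{irregularity} $q(W)$ of a $k$-variety $W$ is the dimension of the Albanese variety of a smooth projective model of $W$. It is a birational invariant, it does not change under extension of $k$, and it is additive in products. If $q(W)=0$, then every rational map from $W$ to an abelian variety $A$ over $k$ is constant, that is,
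\begin{equation} \label{eq:q0}
A(k(W)) = A(k).
\end{equation}

The variety $W$ has the \emph{Hilbert property} if the following holds. For every smooth dense open subset $W' \subseteq W$ and every finite family of connected finite \'etale covers $Z_j \rightarrow W'$ of degree at least $2$, some point of $W'(k)$ lifts to none of the sets $Z_j(k)$. Since the $Z_j$ are dominated by a single connected cover, it suffices that every connected finite \'etale cover of a smooth affine open subset of $W$ have a connected fiber over some $k$-point. The field $k$ is Hilbertian if and only if the affine line has the Hilbert property.

We say that $k$ \emph{satisfies $(\mathrm{P})$} if every $k$-variety of irregularity zero has a $k$-point.

\begin{lemma} \label{lem:P}
If $k$ satisfies $(\mathrm{P})$, then so does every algebraic extension $k'$ of $k$.
\end{lemma}

\begin{proof}
Let $W$ be a $k'$-variety with $q(W)=0$. We may assume that $W$ is affine and, as $W$ descends to a finite extension of $k$, that $k'/k$ is finite. Over $\overline{k}$, the Weil restriction of $W$ to $k$ is a product of conjugates of $W$. It is therefore a $k$-variety of irregularity zero, and its $k$-points are the $k'$-points of $W$.
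\end{proof}

\subsection{Fundamental groups and abelian schemes} \label{ssec:facts}

We write $\pi_1$ for the \'etale fundamental group and omit base points. Let $V$ be a smooth $k$-variety. We shall use the following facts.

\smallskip
\noindent
(F1) Let $Y \rightarrow V$ be a morphism of smooth $k$-varieties such that $\pi_1(Y) \rightarrow \pi_1(V)$ is surjective. Then connected finite \'etale covers of $V$ remain connected over $Y$, and every section over $Y$ of a finite \'etale cover of $V$ comes from a section over $V$. The surjectivity holds if the generic fiber of $Y \rightarrow V$ is geometrically integral, for example if $Y$ is open in $V$. The map $\G_{k(V)} \rightarrow \pi_1(V)$ is also surjective.

\smallskip
\noindent
(F2) If $\cA$ is an abelian scheme over $V$, then $\cA(V) = \cA(k(V))$ \cite[\S8.4, Corollary 6]{BLR90}. If $k$ is finitely generated, then this group is finitely generated \cite{LN59}.

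\smallskip
\noindent
(F3) Let $\cA'$ and $\cA$ be abelian schemes over $V$, and let $T_\ell \cA' \rightarrow T_\ell \cA$ be a homomorphism between their $\ell$-adic Tate modules, viewed as sheaves on $V$. If it is induced by a homomorphism of abelian varieties at one point of $V$, closed or not, then it is induced by a homomorphism $\cA' \rightarrow \cA$. This is the main theorem of \cite{Gro66}.

\section{Two general results} \label{sec:two}

The proof of Theorem \ref{thm:intro} rests on two independent statements. Proposition \ref{prop:curve} lets us add a point to a variety by a finite extension without enlarging a given Mordell--Weil group. Proposition \ref{prop:param} provides the varieties to which points have to be added.

\subsection{Restricting sections of abelian schemes to curves} \label{ssec:curves}

N\'eron's specialization theorem produces injective specializations of Mordell--Weil groups. We need surjective ones, and we find them at the generic points of suitable curves. Over uncountable fields, the restriction of sections to very general curves was studied by Graber and Starr \cite{GS13}. For us it is essential that the curve be defined over the given finitely generated field.

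\begin{proposition} \label{prop:curve}
Let $k$ be a finitely generated field, $V$ a smooth affine $k$-variety, $f$ a non-constant regular function on $V$, and $\cA$ an abelian scheme over $V$. Then there is a smooth closed $k$-curve $Y \subseteq V$ such that
\begin{enumerate}
\item $f$ is not constant on $Y$,
\item the map $\pi_1(Y) \rightarrow \pi_1(V)$ is surjective,
\item the restriction map $\cA(V) \rightarrow \cA(Y)$ is bijective.
\end{enumerate}
\end{proposition}

The proof uses the specialization of N\'eron--Severi groups. The next lemma and its proof go back to Terasoma \cite{Ter85}, Serre \cite[\S10.6]{Ser97a}, and Andr\'e \cite[\S5]{And96}; see also \cite{MP12}. We include the argument because we need the line bundles to be defined over $k$. Fix an embedding $\overline{k} \subseteq \C$.

\begin{lemma} \label{lem:NS}
Let $k$ be a finitely generated field, $U$ a dense open subset of an affine space over $k$, and $\cX \rightarrow U$ a smooth projective morphism with geometrically connected fibers. Then there is $u \in U(k)$ with the following property. For every line bundle $L$ on the fiber $\cX_u$, there are an integer $m \geq 1$ and a line bundle $\cL$ on $\cX$ such that $\cL|_{\cX_u} \otimes L^{-m}$ is algebraically trivial over $\overline{k}$.
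\end{lemma}

\begin{proof}
Fix a prime $\ell$, and let $\Pi$ be the image of $\pi_1(U)$ acting on the cohomology group $H^2(-,\Q_\ell(1))$ of a geometric fiber. As $\Pi$ is a compact $\ell$-adic Lie group, its Frattini subgroup $\Phi$ is open \cite[\S10.6]{Ser97a}. Since $k$ is Hilbertian, there is $u \in U(k)$ such that the induced map $\G_k \rightarrow \Pi/\Phi$ is surjective. Then $\G_k \rightarrow \Pi$ is surjective as well.

Let $L$ be a line bundle on $\cX_u$. Its $\ell$-adic Chern class is fixed by $\G_k$, hence by $\pi_1(U)$. By comparison, $c_1(L) \in H^2(\cX_u(\C),\Q)$ is fixed by the topological fundamental group of $U(\C)$. Let $\overline{\cX}$ be a smooth projective compactification of $\cX$ over $k$. By \cite[Th\'eor\`eme 4.1.1]{Del71}, the class $c_1(L)$ lies in the image of
$$H^2(\overline{\cX}(\C),\Q) \longrightarrow H^2(\cX_u(\C),\Q).$$
This map is a morphism of polarizable Hodge structures, and these form a semisimple category. Hence $c_1(L)$ is the image of a Hodge class. By the Lefschetz theorem on $(1,1)$-classes, some line bundle $\cL'$ on $\overline{\cX}_{\C}$ restricts to a bundle that is numerically equivalent to a positive power of $L$.

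The N\'eron--Severi groups of $\overline{\cX}$ over $\overline{k}$ and over $\C$ agree, so we may take $\cL'$ to be defined over a finite Galois extension $k'/k$. As $u$ and $L$ are defined over $k$, the restrictions to $\cX_u$ of all conjugates of $\cL'$ are numerically equivalent to the same power of $L$. Thus the norm of $\cL'$ is a line bundle on $\overline{\cX}$ whose restriction is numerically equivalent to a positive power of $L$. Every numerically trivial line bundle has an algebraically trivial power, so a suitable power of this norm is the required $\cL$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Let $d = \dim V$. If $d=1$, take $Y=V$. Assume $d \geq 2$. We proceed in four steps.

\smallskip
\noindent
\emph{Step 1: choice of the curve.} Embed $V$ as a closed subvariety of $\mathbb{A}^n_k$. Let $\Lambda$ be the affine space of $(d-1)$-tuples $(\lambda_1,\dots,\lambda_{d-1})$ of polynomials of degree at most one on $\mathbb{A}^n_k$, and let $I \subseteq V \times \Lambda$ be defined by $\lambda_1 = \dots = \lambda_{d-1} = 0$. Solving for the constant terms gives an isomorphism over $V$
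\begin{equation} \label{eq:incidence}
I \cong V \times \mathbb{A}^{n(d-1)}_k .
\end{equation}
By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jou83}, there is a dense open subset $U \subseteq \Lambda$ such that $\cY = I \times_\Lambda U \rightarrow U$ is smooth, with geometrically integral fibers of dimension one. We shrink $U$ three times.

First, the locus in $I$ where the $d$-form $\mathrm{d}f \wedge \mathrm{d}\lambda_1 \wedge \dots \wedge \mathrm{d}\lambda_{d-1}$ on $V$ does not vanish is open, non-empty, and smooth over $\Lambda$. We may assume that $U$ lies in its image. Then $f$ is non-constant on each fiber $\cY_u$.

Secondly, by the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2 and \S5.1]{GM88}, the inclusion $\cY_u(\C) \subseteq V(\C)$ is surjective on fundamental groups for all $u$ in a dense Zariski-open subset of $\Lambda_\C$. Such a subset contains all $k$-points of a dense open subset of $\Lambda$. As $\cY_u$ and $V$ are geometrically connected, we may therefore assume that $\pi_1(\cY_u) \rightarrow \pi_1(V)$ is surjective for all $u \in U(k)$.

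Thirdly, let $\cB$ be the abelian scheme dual to $\cA$, so that $\cA = \Pic^0_{\cB/V}$. The morphism $\cB_{\cY} = \cB \times_V \cY \rightarrow U$ is smooth and quasi-projective, with geometrically integral fibers. Choose a smooth projective compactification of its generic fiber and spread it out. After shrinking $U$, we obtain a smooth projective morphism $\cX \rightarrow U$ with geometrically connected fibers, such that $\cB_{\cY}$ is an open subscheme of $\cX$.

Let $u \in U(k)$ be given by Lemma \ref{lem:NS}, and put $Y = \cY_u$ and $X = \cX_u$. Then (1) and (2) hold.

\smallskip
\noindent
\emph{Step 2: the contribution of $\Pic^0(X)$.} Let $P$ be the abelian variety $\Pic^0_{X/k}$. The inclusion $\cB_Y \subseteq X$ gives a $Y$-morphism $\cB_Y \rightarrow X \times Y$. Pulling back line bundles along it defines a homomorphism of abelian schemes
$$\varphi : P \times Y \longrightarrow \cA_Y .$$
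The Tate modules of both sides are restrictions of sheaves on $V$. By (2), the map $T_\ell \varphi$ extends to a homomorphism $T_\ell(P \times V) \rightarrow T_\ell \cA$. Applying (F3) at the generic point of $Y$, we see that $\varphi$ extends to a homomorphism $P \times V \rightarrow \cA$. In particular, for each $\mu \in P(k)$, the section $\varphi(\mu) \in \cA(Y)$ extends to $V$.

\smallskip
\noindent
\emph{Step 3: every section over $Y$ has a multiple that extends to $V$.} Let $a \in \cA(Y)$. Represent $a$ by a line bundle on $\cB_Y$, and extend this bundle to a line bundle $L$ on the smooth variety $X$. Let $m$ and $\cL$ be as in Lemma \ref{lem:NS}, and let $\mu \in P(k)$ be the class of $\cL|_X \otimes L^{-m}$. The restriction of $\cL$ to $\cB_{\cY}$ defines a $V$-morphism $b : \cY \rightarrow \Pic_{\cB/V}$, and
\begin{equation} \label{eq:b}
b|_Y = ma + \varphi(\mu).
\end{equation}
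The subscheme $\cA = \Pic^0_{\cB/V}$ is open and closed in $\Pic_{\cB/V}$, and $\cY$ is connected. Hence \eqref{eq:b} shows that $b$ takes its values in $\cA$. By \eqref{eq:incidence}, the generic fiber of $\cY \rightarrow V$ is open in an affine space, so $b$ is constant on it. By (F2), it follows that $b$ is the pullback of an element of $\cA(V)$. Together with \eqref{eq:b} and Step 2, this gives $c \in \cA(V)$ with $c|_Y = ma$.

\smallskip
\noindent
\emph{Step 4: conclusion.} The inverse image of $c$ under multiplication by $m$ is a finite \'etale cover of $V$, and $a$ is a section of this cover over $Y$. By (2) and (F1), the section $a$ extends to $V$. This proves surjectivity in (3). If $c' \in \cA(V)$ restricts to zero on $Y$, the same argument shows that $c'$ is divisible in $\cA(V)$ by every positive integer. As $\cA(V)$ is finitely generated by (F2), we get $c'=0$.
\end{proof}

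\subsection{Parameter spaces of irregularity zero} \label{ssec:param}

Now let $k$ be any field of characteristic zero.

\begin{proposition} \label{prop:param}
Let $\alpha$ be a finite split embedding problem over $k$. Then there is a $k$-variety $W$ with $q(W)=0$ such that $\alpha$ has a regular solution if $W(k) \neq \emptyset$. In particular, Conjecture \ref{conj:DD} holds over every field that satisfies $(\mathrm{P})$.
\end{proposition}

For the regular inverse Galois problem, the corresponding statement is \cite[Proposition 4.1]{Ye26}. To treat embedding problems, we twist a Hurwitz space, as Fried and V\"olklein do in \cite{FV92}. A geometrically integral component of the twist is found by solving $\alpha$ over a pseudo algebraically closed (PAC) regular extension of $k$, a device used in \cite[\S3.2]{FLP19}.

Let $N$ be a non-trivial finite group, and let $\Conf_r$ be the space of $r$-element subsets of the affine line. Let $H = H_r(N)$ be the Hurwitz scheme over $\Q$ of geometrically connected $N$-covers of $\mathbb{P}^1$ with $r$ branch points, unramified at $\infty$, with a marked point above $\infty$. It is a fine moduli space, and it is finite \'etale over $\Conf_r$; see \cite[\S11]{LWZ24}. In particular, $H$ is smooth and affine. For a field $M$, the set $H(M)$ consists of the isomorphism classes of triples $(E,\iota,\mathfrak{p})$, where
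\begin{itemize}
\item $E/M(T)$ is a Galois extension, regular over $M$, with $r$ geometric branch points, none of them $\infty$,
\item $\iota : N \rightarrow \Gal(E/M(T))$ is an isomorphism,
\item $\mathfrak{p}$ is an $M$-rational place of $E$ above $\infty$.
\end{itemize}
The covering $H(\C) \rightarrow \Conf_r(\C)$ is given by the action of the braid group on the $r$-tuples of non-trivial elements of $N$ that generate $N$ and have product one.

Each branch point has an inertia class, which is a conjugacy class of $N$. Given an integer $B$, call a cover \emph{$B$-full} if each class that occurs as an inertia class occurs more than $B$ times. This condition does not depend on the choice of roots of unity used to define inertia classes, and it is constant on each connected component of $H_{\overline{\Q}}$.

\begin{lemma} \label{lem:LL}
There is an integer $B$, depending only on $N$, such that for every $r$, each connected component of $H_r(N)_{\overline{\Q}}$ parametrizing $B$-full covers has irregularity zero.
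\end{lemma}

\begin{proof}
This is the argument of \cite[\S4]{Ye26}. We work over $\C$. Let $c_1,\dots,c_s$ be distinct conjugacy classes that together generate $N$. Let $Z$ be a component of $H_\C$ whose covers have $n_j \geq 1$ branch points of class $c_j$, for $1 \leq j \leq s$, and no others. Sorting the branch points by their classes gives a morphism
$$Z \longrightarrow \Conf_{n_1,\dots,n_s}$$
to the space of $s$-tuples of disjoint subsets of the affine line of sizes $n_1,\dots,n_s$.

We use \cite[Theorem 1.4.2]{LL25}, in degree one and for the rack $c_1 \cup \dots \cup c_s$. It states that this morphism induces an isomorphism on $H_1(-,\Q)$ as soon as all $n_j$ exceed a constant that depends only on $c_1,\dots,c_s$. Let $B$ be an integer exceeding the finitely many constants that arise in this way from $N$, and suppose that all $n_j > B$.

Since $\Conf_{n_1,\dots,n_s}$ is open in an affine space, its $H^1$ has no part of weight one. Hence neither has $H^1(Z,\Q)$. By \cite[Corollaire 3.2.17]{Del71}, the weight one part of $H^1(Z,\Q)$ is the image of $H^1(\overline{Z},\Q)$, where $\overline{Z}$ is a smooth projective compactification of $Z$. The restriction map is injective in degree one, so $H^1(\overline{Z},\Q)=0$ and $q(Z)=0$.
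\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:param}]
Write $\alpha$ as the projection $N \rtimes \Gamma \rightarrow \Gamma = \Gal(L/k)$, and let $\theta_\gamma \in \Aut(N)$ be conjugation by $\gamma \in \Gamma$. We may assume $N \neq 1$. Let $B \geq 1$ be as in Lemma \ref{lem:LL}. We first construct a twist of $H = H_r(N)$ for arbitrary $r$, and then choose $r$ and a component.

For $\theta \in \Aut(N)$, the rule $x = (E,\iota,\mathfrak{p}) \mapsto x^\theta = (E,\iota \circ \theta,\mathfrak{p})$ defines an automorphism of $H$ over $\Q$. This is a right action of $\Aut(N)$. As $H$ is affine, Galois descent yields a $k$-scheme $H'$ with $H'_L \cong H_L$ such that, for every regular extension $M/k$,
\begin{equation} \label{eq:twist}
H'(M) = \{ x \in H(LM) \, : \, \gamma \cdot x = x^{\theta_\gamma} \text{ for all } \gamma \in \Gamma \}.
\end{equation}
Here $\gamma \cdot x$ denotes the action of $\Gamma = \Gal(LM/M)$ on points. For $x = (E,\iota,\mathfrak{p})$, the equality $\gamma \cdot x = x^{\theta_\gamma}$ means that the automorphism $\gamma$ of $LM(T)$ extends to an automorphism $\widetilde{\gamma}$ of $E$ with
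\begin{equation} \label{eq:lift}
\widetilde{\gamma}(\mathfrak{p}) = \mathfrak{p} \qquad \text{and} \qquad \widetilde{\gamma} \, \iota(\nu) \, \widetilde{\gamma}^{-1} = \iota(\theta_\gamma(\nu)) \quad \text{for all } \nu \in N.
\end{equation}

Suppose $x \in H'(k)$. No non-trivial element of $\iota(N)$ fixes $\mathfrak{p}$, so each $\widetilde{\gamma}$ is unique, and $\gamma \mapsto \widetilde{\gamma}$ is a homomorphism. By \eqref{eq:lift}, we obtain a faithful action of $N \rtimes \Gamma$ on $E$ over $k(T)$ that induces $\alpha$ on $L$. As $[E:k(T)] = |N| \cdot |\Gamma|$ and $E$ is regular over $L$, this is a regular solution of $\alpha$. It therefore suffices to find, for some $r$, a component $W$ of $H'$ that is a $k$-variety of irregularity zero.

Let $M$ be a PAC field that is regular over $k$ \cite[Proposition 13.4.6]{FJ08}. As $M$ is ample, $\alpha_M$ has a regular solution $E/M(T)$ by \cite[Main Theorem A]{Pop96}. After a change of variable, neither $0$ nor $\infty$ is a branch point. Put $S = T^{1/(B+1)}$. The Galois extensions $E\overline{M}$ and $\overline{M}(S)$ of $\overline{M}(T)$ have no common branch point, so they are linearly disjoint. Thus $E(S)/M(S)$ is again a regular solution of $\alpha_M$. In it, each branch point of $E$ is replaced by $B+1$ branch points with the same inertia class. We may therefore assume that the $N$-cover $E/LM(T)$ is $B$-full.

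Identify $\Gal(E/M(T))$ with $N \rtimes \Gamma$. The fixed field $E^\Gamma$ is regular over $M$, and $E = E^\Gamma L$. As $M$ is PAC, the field $E^\Gamma$ has infinitely many $M$-rational places. Choose one that does not lie over a branch point, and change the variable so that it lies over $\infty$. Its unique extension $\mathfrak{p}$ to $E$ is $LM$-rational and fixed by $\Gamma$. By \eqref{eq:twist} and \eqref{eq:lift}, we have found a point $x \in H'(M)$, with $r$ the number of branch points of $E$.

Let $W$ be the connected component of $H'$ that contains the image of $x$. It is smooth and has a point over the regular extension $M$ of $k$, so it is geometrically integral. Hence $W_{\overline{k}}$ is the base change of a connected component of $H_{\overline{\Q}}$, and this component parametrizes $B$-full covers. By Lemma \ref{lem:LL}, we have $q(W)=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:intro}} \label{sec:proof}

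In this section we prove the following statement about rational points. In view of Proposition \ref{prop:param}, it is stronger than Theorem \ref{thm:intro}.

\begin{theorem} \label{thm:main}
Let $k$ be a finitely generated field of characteristic zero, and let $F$ be the function field of a $k$-curve. Then there is an algebraic extension $K/F$, regular over $k$, with the following properties.
\begin{enumerate}
\item Every abelian variety $A$ over $K$ has a model $A'$ over a finite subextension $F'$ of $K/F$ such that $A(K) = A'(F')$, and such that $\G_K$ and $\G_{F'}$ have the same image in $\Aut(A(\overline{K})_{\mathrm{tors}})$. In particular, $A(K)$ is finitely generated.
\item A $K$-variety $W$ has the Hilbert property if and only if $q(W)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:tate}
For all abelian varieties $A$ and $B$ over such a field $K$, and every prime $\ell$, the natural map
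$$\Hom_K(A,B) \otimes \Z_\ell \longrightarrow \Hom_{\G_K}(T_\ell A, T_\ell B)$$
is bijective.
\end{corollary}

\begin{proof}
The map is injective over any field. Apply Theorem \ref{thm:main}(1) to $A \times B$. The conclusion persists when $F'$ is enlarged inside $K$, so we may assume that the model is a product of models $A'$ and $B'$ of $A$ and $B$. Then the target equals $\Hom_{\G_{F'}}(T_\ell A', T_\ell B')$. By Faltings' theorem over finitely generated fields \cite[Chapter VI]{FW84}, this is $\Hom_{F'}(A',B') \otimes \Z_\ell$.
\end{proof}

We first derive the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:intro} under Theorem \ref{thm:main}]
Apply Theorem \ref{thm:main} with $k=\Q$ and $F = \Q(t)$. The resulting field $K$ satisfies $(\mathrm{P})$, and by Lemma \ref{lem:P} so do its algebraic extensions. Proposition \ref{prop:param} then gives (1). If $K'/K$ is finite and $A$ is an abelian variety over $K'$, then $A(K')$ is the group of $K$-points of the Weil restriction of $A$. This gives (2).

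The affine line has irregularity zero, so $K$ is Hilbertian. By (1) and \cite[Lemma 16.4.2]{FJ08}, every finite split embedding problem over $K$ has a solution. Severi--Brauer varieties have irregularity zero too, so every algebraic extension of $K$ has trivial Brauer group. Hence $\G_K$ has cohomological dimension at most one, and so it is projective \cite[Chapter II, \S3.1 and Chapter I, \S5.9]{Ser97b}.

Now let $\alpha : G \rightarrow \Gal(L/K)$ be any finite embedding problem, with kernel $N$. By projectivity, the restriction map $\G_K \rightarrow \Gal(L/K)$ lifts to a homomorphism $\psi : \G_K \rightarrow G$. The split embedding problem $N \rtimes \psi(\G_K) \rightarrow \psi(\G_K)$ has a solution. Composing it with the epimorphism $N \rtimes \psi(\G_K) \rightarrow G$, $(\nu,g) \mapsto \nu g$, gives a solution of $\alpha$. As $K$ is countable, Iwasawa's theorem \cite[Theorem 24.8.1]{FJ08} shows that $\G_K$ is free of countably infinite rank. This proves (3).
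\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Let $X$ be a smooth projective curve of genus at least $2$ with a $K'$-point, and embed it in its Jacobian $J$. As $J(K')$ is finitely generated, there is a finitely generated subfield of $K'$ over which $X$, the embedding, and all points of $J(K')$ are defined. By the Mordell conjecture over that subfield \cite[Chapter VI]{FW84}, the set $X(K')$ is finite. In particular, the curve $x^4+y^4=1$ has a smooth rational point and only finitely many points over every subfield of $K'$.
\end{proof}

It remains to prove Theorem \ref{thm:main}. The field $K$ will be the union of the function fields in a tower of $k$-curves. The next lemma provides one step of this tower.

\begin{lemma} \label{lem:step}
Let $k$ be a finitely generated field, and let $C$ be a smooth affine $k$-curve with function field $E$. Let $A$ be an abelian variety over $E$, let $W$ be a smooth affine $E$-variety with $q(W)=0$, and let $Z \rightarrow W$ be a connected finite \'etale cover. Then there are a smooth affine $k$-curve $C'$ with function field $E'$, a dominant morphism $C' \rightarrow C$, and a point $x \in W(E')$ such that
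\begin{enumerate}
\item[(a)] the map $\pi_1(C') \rightarrow \pi_1(C)$ is surjective,
\item[(b)] $A(E') = A(E)$, and $A_{E'}$ extends to an abelian scheme over $C'$,
\item[(c)] the fiber $Z_x$ is the generic fiber of a connected finite \'etale cover of $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), we may replace $C$ by a dense open subset. So we may assume that $A$ extends to an abelian scheme $\cA$ over $C$, that $W$ extends to a smooth affine morphism $V \rightarrow C$, and that $Z$ extends to a finite \'etale cover $\cZ \rightarrow V$. The schemes $V$ and $\cZ$ are smooth over $C$ with integral generic fibers, so they are integral. The function field $E(W)$ of $V$ is regular over $E$, hence over $k$. Thus $V$ is a smooth affine $k$-variety.

Apply Proposition \ref{prop:curve} to $V$, to the abelian scheme $\cA_V$, and to the pullback $f$ of a non-constant regular function on $C$. Let $C' \subseteq V$ be the resulting curve. It dominates $C$ because $f$ is not constant on it, so its generic point defines a point $x \in W(E')$.

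Both maps $\pi_1(C') \rightarrow \pi_1(V) \rightarrow \pi_1(C)$ are surjective, the second by (F1). This gives (a). By (F1) again, the cover $\cZ \times_V C'$ of $C'$ is connected, which gives (c). Finally, (F2) and \eqref{eq:q0} yield
$$\cA_V(V) = A(E(W)) = A(E) \qquad \text{and} \qquad \cA_V(C') = A(E').$$
Under these identifications, the restriction map $\cA_V(V) \rightarrow \cA_V(C')$ is the inclusion $A(E) \subseteq A(E')$. It is surjective by the choice of $C'$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct smooth affine $k$-curves and dominant morphisms
$$C_0 \longleftarrow C_1 \longleftarrow C_2 \longleftarrow \cdots,$$
with function fields $F = K_0 \subseteq K_1 \subseteq K_2 \subseteq \cdots$ inside $\overline{F}$. Let $C_0$ be any smooth affine model of $F$. Fix a surjection $i \mapsto (j(i),n(i))$ from $\Z_{\geq 0}$ onto $\Z_{\geq 0}^2$ such that $j(i) \leq i$ for all $i$. Each field $K_j$ will be countable. As soon as it is constructed, we enumerate the isomorphism classes of triples $(A,W,Z)$ over $K_j$ as in Lemma \ref{lem:step}.

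Suppose that $C_0,\dots,C_i$ have been constructed. Take the $n(i)$-th triple over $K_{j(i)}$, and let $(A_i,W_i,Z_i)$ be its base change to $K_i$. If $Z_i$ is not connected, replace it by one of its connected components. Apply Lemma \ref{lem:step} to the curve $C_i$, the abelian variety $\prod_{h \leq i} (A_h)_{K_i}$, and the cover $Z_i \rightarrow W_i$. Call the resulting curve $C_{i+1}$, and the resulting point $x_i \in W_i(K_{i+1})$.

Let $K = \bigcup_i K_i$. This field is algebraic over $F$ and regular over $k$. For $j \geq i$, the composition $\G_{K_j} \rightarrow \pi_1(C_j) \rightarrow \pi_1(C_i)$ is surjective by (F1) and Lemma \ref{lem:step}(a). Since $\G_K$ is the intersection of the decreasing sequence of compact groups $\G_{K_j}$, it follows that
\begin{equation} \label{eq:surj}
\G_K \longrightarrow \pi_1(C_i) \quad \text{is surjective for every } i.
\end{equation}

We prove (1). An abelian variety $A$ over $K$ descends to some $K_j$, so $A \cong (A_i)_K$ for some $i$. Put $F' = K_{i+1}$ and $A' = (A_i)_{F'}$. By Lemma \ref{lem:step}(b), we have $A_i(K_{h+1}) = A_i(K_h)$ for all $h \geq i$. Hence $A(K) = A'(F')$, and this group is finitely generated by (F2). Moreover, $A'$ extends to an abelian scheme over $C_{i+1}$, so $\G_{F'}$ acts on its torsion points through $\pi_1(C_{i+1})$. By \eqref{eq:surj}, the subgroup $\G_K$ has the same image.

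Next, we prove that a $K$-variety $W$ with $q(W)=0$ has the Hilbert property. By \S\ref{ssec:var}, we may assume that $W$ is smooth and affine, and it suffices to show that every connected finite \'etale cover $Z \rightarrow W$ has a connected fiber over some $K$-point. The cover descends to some $K_j$, and it is connected over every field between $K_j$ and $K$. It is therefore the base change of $Z_i \rightarrow W_i$ for some $i$. By Lemma \ref{lem:step}(c), the fiber of $Z_i$ at $x_i$ corresponds to a transitive $\pi_1(C_{i+1})$-set. By \eqref{eq:surj}, the group $\G_K$ acts transitively on this set. So the fiber of $Z$ at $x_i \in W(K)$ is connected.

Finally, let $W$ be a $K$-variety with $q(W)>0$. To show that it does not have the Hilbert property, we may assume that it is open in a smooth projective variety and has a $K$-point. Let $a : W \rightarrow A$ be the Albanese morphism defined by this point. By (1), there is a finite set $c_1,\dots,c_s$ of representatives of $A(K)/2A(K)$. Put
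$$Z_j' = \{ (w,y) \in W \times A \, : \, a(w) = 2y + c_j \}.$$
Each $Z_j'$ is a finite \'etale cover of $W$ of degree $4^{q(W)} \geq 2$. It is geometrically connected, because $a$ is surjective on geometric fundamental groups. Every point of $W(K)$ lifts to one of the sets $Z_j'(K)$. Hence $W$ does not have the Hilbert property, and (2) is proved.
\end{proof}

\begin{remark}
By Theorem \ref{thm:main}(2), every smooth surface in $\mathbb{P}^3_K$ has a Zariski-dense set of $K$-points. So the analogue of the Bombieri--Lang conjecture fails over $K$, although the Mordell conjecture holds there.
\end{remark}

\begin{remark} \label{rem:algebraic}
Our method does not produce a field algebraic over $\Q$. For that, one would need the following analogue of Lemma \ref{lem:step}(b): given an abelian variety $A$ and a variety $W$ with $q(W)=0$ over a number field $E$, there is a finite extension $E'/E$ with $W(E') \neq \emptyset$ and $A(E') = A(E)$. Mazur and Rubin \cite{MR18} construct, under suitable hypotheses, many cyclic extensions with $A(E')=A(E)$, but their construction does not produce points on a prescribed $W$. We are unable to prove this analogue.
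\end{remark}

\end{document}
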